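\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}{Lemma}[section]
\newtheorem{pp}{Proposition}[section]
\newtheorem{problem}{Problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\e}{\mathbf e}
\newcommand{\dbar}{\partial_{\bar z}}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Scattering Rigidity in the Causal Past of an Observer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a globally hyperbolic spacetime that is known near a Cauchy hypersurface and near one world line issuing from it. We prove three results about the whole chronological past of the world line, back to the hypersurface. (i) The scattering relation of the nearly lightlike timelike geodesics reaching the observer determines this region among all smooth spacetimes, if the given metric is Gevrey of any order, or is smooth and stationary. (ii) The time separation function does so as well, if the unknown region has no lightlike cut points. (iii) The linearized statement holds for every smooth metric. In (i) and (iii) conjugate points and cut points are allowed, and no convexity, foliation, smallness or topological condition is imposed. The region recovered is optimal. The main tool is a nonlinear Holmgren type theorem for the geodesic flow, proved by a weighted $\bar\partial$ estimate on a space of complex directions.
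\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $(N,g)$ be a smooth globally hyperbolic spacetime of dimension $n\ge3$ and signature $(-,+,\dots,+)$, with a spacelike Cauchy hypersurface $\Sigma$. An \emph{observation set} is a connected open set $E\supset\Sigma$. We write
\[
E^+=E\cap I^+(\Sigma),\qquad W=I^-(E)\cap I^+(\Sigma).
\]
There are two basic examples. In the first, $E$ is an arbitrarily thin neighborhood of the union of $\Sigma$ and a timelike curve starting on it. Then $W$ is everything this observer can see after the time $\Sigma$. In the second, $E$ is the complement, assumed connected, of a compact set $K\subset I^+(\Sigma)$. Then $W=I^+(\Sigma)$ contains $K$.

The geodesic of a future causal vector $w\in TE^+$ meets $\Sigma$ exactly once. Let $S(w)$ be its velocity there. We call $S$ the \emph{scattering relation}. It tells where, and with what velocity, an observed particle started. It does not record the travel time.

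\begin{problem}[\textbf{Scattering rigidity for an observer}]
Do $g|_E$ and $S$ determine $(W,g)$ up to an isometry?
\end{problem}

For an analytic metric, $g|_E$ already fixes the local geometry everywhere, and the data serve to fix the global structure. Without analyticity the data must determine the local geometry too. This problem is not elliptic, since no causal geodesic is conormal to a timelike covector. In particular, one cannot pass from the linear to the nonlinear problem by the usual stability argument.

\subsection{Main results}
Let $(N_j,g_j,\Sigma_j,E_j)$, $j=1,2$, be as above. An \emph{identification} is a time orientation preserving isometry $\varphi_0:E_1\to E_2$ with $\varphi_0(\Sigma_1)=\Sigma_2$. A statement holds \emph{near the light cone} if it holds for all timelike vectors in some neighborhood, in $TE^+$, of the future lightlike vectors. A metric is \emph{Gevrey} if each point has a smooth chart in which $|\partial^\alpha g_{ij}|\le C^{|\alpha|+1}(\alpha!)^{\mathsf s}$ for some $C$ and some $\mathsf s\ge1$. This class contains the analytic metrics. It also admits partitions of unity, so a Gevrey metric can be altered inside any ball.

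\begin{thm}\label{thm:main}
Let $\varphi_0:E_1\to E_2$ be an identification such that
\begin{equation}\label{eq:data}
d\varphi_0\circ S_1=S_2\circ d\varphi_0\quad\text{near the light cone.}
\end{equation}
Assume either that
\begin{enumerate}
\item[(a)] one of the two metrics is Gevrey, or that
\item[(b)] $g_1$ has a timelike Killing field.
\end{enumerate}
Then $\varphi_0|_{E_1^+}$ extends to an isometry $W_1\to W_2$.
\end{thm}

In both cases the other metric is an arbitrary smooth one. The region $W$ is optimal, because a small change of the metric supported in $I^+(\Sigma)\setminus\overline W$ leaves the data unchanged. The connectedness of $E$ cannot be dropped. To see this, take $g_j=-dt^2+a_j(t)^2dx^2$ on $\R^n$, where $a_1-1$ is a small Gevrey bump supported in $(0,\frac12)$ and $a_2(t)=a_1(t-\frac12)$. Let $E_j=\{t\notin[0,1]\}$ and $\Sigma_j=\{t=-1\}$. Conservation of spatial momentum gives $S_1=S_2$. An isometry extending the identity would fix the $t$-lines pointwise, so there is none.

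Next we turn to the time separation functions $d_j$. A causal geodesic segment \emph{has no cut point} if it is still maximizing when slightly prolonged to the future.

\begin{thm}\label{thm:sep}
Let $\varphi_0:E_1\to E_2$ be a diffeomorphism with $\varphi_0(\Sigma_1)=\Sigma_2$ and
\[
d_1(p,q)=d_2(\varphi_0(p),\varphi_0(q)),\qquad p,q\in E_1.
\]
Suppose that lightlike geodesic segments in $W_1\setminus E_1$ have no cut points, and that \emph{(a)} or \emph{(b)} holds. Then $\varphi_0|_{E_1^+}$ extends to an isometry $W_1\to W_2$.
\end{thm}

The linear problem needs nothing beyond smoothness.

\begin{thm}\label{thm:lin}
Let $h$ be a smooth symmetric $2$-tensor on $N$, and let $Y_0$ be a vector field on $E$ with $\mathcal L_{Y_0}g=h$. Suppose that
\begin{equation}\label{eq:lindata}
\int_0^1h(\dot\gamma,\dot\gamma)\,dt=2g(Y_0,\dot\gamma)\big|_{t=0}^{t=1}
\end{equation}
for the geodesics $\gamma:[0,1]\to N$ from $\Sigma$ to $E^+$ with $\dot\gamma(1)$ near the light cone. Then $Y_0|_{E^+}$ extends to a vector field $Y$ on $W$ with $\mathcal L_Yg=h$.
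\end{thm}

For $Y_0=0$ this is injectivity, up to gauge, of the ray transform over the observed geodesics. For $h=0$ it says that continuous symmetries of the data are symmetries of $W$. We do not know whether Theorem \ref{thm:main} holds for two arbitrary smooth metrics.

All three results come from the following local theorem. It uses only the geodesics near one direction.

\begin{thm}\label{thm:local}
Let $g$ be a smooth semi-Riemannian metric, $\gamma_0$ a geodesic defined on $[-1,1]$, and $x_0=\gamma_0(0)$. Let $f$ be a smooth function with $f(x_0)=0$, $df(x_0)\ne0$, $(f\circ\gamma_0)''(0)>0$, and $f(\gamma_0(t))>0$ for $t\ne0$.
\begin{enumerate}
\item[(i)] Let $\hat g$ be a smooth metric equal to $g$ on $\{f>0\}$, and let one of $g,\hat g$ be Gevrey. Suppose that for each $g$-geodesic near $\gamma_0$ there is a $\hat g$-geodesic on $[-1,1]$ with the same velocities at $\pm1$. Then near $x_0$ there is a diffeomorphism $\phi$ with $\phi^*\hat g=g$ that is the identity on $\{f>0\}$.
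\item[(ii)] Let $h$ be a smooth symmetric $2$-tensor that vanishes on $\{f>0\}$ and integrates to zero over the geodesics near $\gamma_0$. Then $h=\mathcal L_Yg$ near $x_0$, with $Y=0$ on $\{f>0\}$.
\end{enumerate}
\end{thm}

The data give a conjugacy $(x,v)\mapsto(y,w)$ between the geodesic flows, and we must show that $y$ is independent of $v$. The real directions in a $2$-plane bound a disc of complex directions. A real function on the circle that extends holomorphically to the disc is constant. We force such an extension by a weighted estimate with a large parameter $\tau$. The estimate holds for smooth metrics because the geodesic vector field is polynomial in $v$. In the linear problem we let $\tau\to\infty$. In the nonlinear problem, if the metrics differ by $\epsilon$, Gevrey regularity allows $\tau=\epsilon^{-\sigma}$. This improves $\epsilon$ to $\epsilon^{1+\sigma/2}$ on a slightly smaller set, and we iterate.

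\subsection{Previous literature}
Our starting point is the work of Yi and Zhang \cite{YZ}. They prove time separation and scattering rigidity for two analytic Lorentzian manifolds, building on Vargo's Riemannian theorem \cite{Var}. The use of timelike data near the light cone, and the cut point condition in Theorem \ref{thm:sep}, come from their paper. Their exterior data lie in a thin layer around the unknown set, whereas our observation set contains a Cauchy hypersurface. Other analytic results are \cite{LOY} and \cite{St2}. Products and stationary metrics are treated, within those classes, in \cite{ADH,UYZ,St1}.

Recovering a spacetime from signals emitted on an early hypersurface was studied in \cite{LOSU}, at the linearized and microlocal level. In \cite{KLU} an observer recovers the conformal structure of a region from light sources that fill the region. No sources in the unknown region are used here.

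For Riemannian metrics, \cite{SUV} proves local rigidity at a strictly convex point, and global rigidity under a convex foliation. That argument is elliptic and uses all tangent directions. Support theorems from the geodesics near one direction are known for analytic metrics \cite{KS,St3}. Statements of this kind fail for general smooth weights \cite{Bom}, and Holmgren's theorem fails for general analytic nonlinear systems \cite{Met}.

Fiberwise holomorphic functions are central to two-dimensional rigidity \cite{PU}. Our disc bundle is a higher-dimensional relative of the twistor spaces of surfaces in \cite{LM,BP}, which are connected to scattering data in \cite{BMP}. The weighted estimate uses H\"ormander's method \cite{Hor}, together with a twisted identity and a curvature computation of Berndtsson \cite{B1,B2}. The function $-e^{-\Phi_0/2}$ below is of Diederich--Forn\ae ss type \cite{DF}.

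\subsection{Outline}
Section \ref{sec:pre} introduces the disc bundle. Section \ref{sec:est} proves the weighted estimate, and Section \ref{sec:weight} constructs the weight. Theorem \ref{thm:local} is proved in Section \ref{sec:local}. Section \ref{sec:cont} turns it into a continuation principle along geodesics. The global theorems are proved in Section \ref{sec:global}.

\section{Preliminaries}\label{sec:pre}

\subsection{Lorentzian geometry}
We use the following standard consequences of global hyperbolicity \cite{ON,BEE}. The set
\[
P(x)=J^-(x)\cap J^+(\Sigma)
\]
is compact, and any neighborhood of it contains $P(x')$ for $x'$ near $x$. Causally related points are joined by a maximizing geodesic. A causal geodesic is not maximizing beyond a conjugate point. We also use that a local isometry or a Killing field on a connected set is determined by its germ at one point.

\subsection{Approximation and interpolation}
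Let $F$ be Gevrey of order $\mathsf s>1$ on the unit ball. After multiplication by a Gevrey cutoff, its Fourier transform is $O(e^{-c|\xi|^{1/\mathsf s}})$. Truncating to $|\xi|\le\tau^{2\mathsf s}$ gives an entire function $F_\tau$ with
\begin{equation}\label{eq:gev}
\|F-F_\tau\|_{C^k(|y|\le1/2)}\le C_ke^{-c\tau^2},\qquad
|\partial^\alpha F_\tau(y)|\le C_\alpha\quad\text{for }|\operatorname{Im}y|\le\tau^{-2\mathsf s}.
\end{equation}
By \emph{interpolation} we mean the following fact. Suppose $F$ ranges over a bounded set of $C^\infty$ and $|F|\le\epsilon$ on a ball of radius $\delta\le1$. Then $|\partial^\alpha F|\le C_{\alpha,\nu}\delta^{-|\alpha|}\epsilon^{1-\nu}$ at the center, for every $\nu>0$.

\subsection{Complex directions}
Let $\Gamma$ be the Christoffel symbols of a smooth torsion-free connection on a ball $O\subset\R^n$, and let $X=v\cdot\partial_x-\Gamma(v,v)\cdot\partial_v$. Norms and dot products are Euclidean. Let $\mathcal P$ be the manifold of oriented $2$-planes $\Pi\not\subset\{x_1=0\}$. Each has a unique positive orthonormal basis $e_1,e_2$ with $dx_1(e_2)=0<dx_1(e_1)$. Put
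\[
B=O\times\mathcal P,\qquad \e=e_1+ie_2,\qquad v=\e+z\bar\e,\qquad\lambda=1-|z|^2,\qquad V=\lambda\partial_z,
\]
where $z$ lies in the closed unit disc $\overline\D$. For $z=e^{2i\vartheta}$ we have $v=2e^{i\vartheta}(e_1\cos\vartheta+e_2\sin\vartheta)$. So the circle $S^1$ parametrizes the real lines in $\Pi$.

A real matrix near the identity maps $\Pi$ to a plane $\Pi'$, and $\e$ to some $p\e'+q\bar\e'$. It therefore maps $v(\Pi,z)$ to $(p+\bar qz)\,v(\Pi',z')$, where $z'=(q+\bar pz)/(p+\bar qz)$. This is a local action on $\mathcal P\times\overline\D$. Let $A^\sharp$ be the vector field generated by a matrix $A$. Then $A^\sharp v=Av+av$ with $a$ affine in $z$. We extend $\sharp$ complex linearly and allow $A$ to depend on the point. For $1\le j\le n$ let $A_j\xi=-i(\e\cdot\xi)\partial_j$, and define on $B\times\overline\D$
\[
Z_0=\e\cdot\partial_x-\Gamma(\e,\cdot)^\sharp,\qquad Z_j=A_j^\sharp,\qquad L_k=Z_k+z\bar Z_k\quad(0\le k\le n).
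\]

\begin{lm}\label{lm:L}
\begin{enumerate}
\item[(i)] $Z_j$ and $\bar Z_j$ are tangent to $B\times S^1$ and project to vector fields on $B$. The functions $Z_jz$ and $\bar Z_jz$ are polynomials in $z$.
\item[(ii)] $[L_j,\bar L_j]=\bar R_j-R_j$, where $R_j$ is a combination of $L_0,\dots,L_n,\bar V$ with coefficients smooth on $B\times\overline\D$.
\item[(iii)] Let $u(x,rv)=r^ku(x,v)$ for all real $r\ne0$, where $k$ is an integer. Use this formula for complex $r$ to regard $u$ as a function on (part of) $B\times S^1$. Then $L_ju=\delta_{j0}Xu+ka_ju$, with $a_j$ polynomial in $z$.
\end{enumerate}
\end{lm}
\begin{proof}
Part (i) follows from the formula for $z'$. Since $\e\cdot\e=0$ and $\e\cdot\bar\e=2$, we have $(A_j+z\bar A_j)v=0$. Hence $L_jx=\delta_{j0}v$ and $L_jv=-\delta_{j0}\Gamma(v,v)+a_jv$, which gives (iii).

For (ii), let $\mathcal D$ consist of the fields whose $x$-component lies in $\C\Pi$. It is spanned by $Z_k,\bar Z_k,\partial_z,\dbar$. As $\lambda Z_k=L_k-z\bar L_k$, the fields in $\lambda\mathcal D$ are smooth combinations of $L_k,\bar L_k,V,\bar V$. We have $[Z_j,\bar Z_j]\in\mathcal D$. For $j=0$ this holds because the $x$-component is $\Gamma(\bar\e,\e)-\Gamma(\e,\bar\e)=0$ modulo $\C\Pi$. Dropping the index,
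\[
[L,\bar L]=\lambda[Z,\bar Z]+(L\bar z)L-(zL\bar z+\bar Lz)\bar Z.
\]
On $S^1$ we have $\bar L=\bar zL$, so the last coefficient equals $L|z|^2=0$ there. Thus $[L,\bar L]$ is a smooth combination of $L_k,\bar L_k,V,\bar V$. It is purely imaginary, so it has the stated form.
\end{proof}

If $\beta$ is holomorphic in $z$, then so are $Z_j\beta$ and $\bar Z_j\beta$. Hence
\begin{equation}\label{eq:key}
\lambda^2\dbar(\lambda^{-1}\bar L_j\beta)=\lambda Z_j\beta+z\bar L_j\beta=L_j\beta.
\end{equation}
For a real function $\Phi$ and $\eta\in\C$ we define the Levi forms
\begin{gather*}
\mathcal H_j\Phi(\eta)=\mathsf A_j\Phi+2\re(\bar\eta\,\mathsf B_j\Phi)+|\eta|^2\mathsf C\Phi,\\
\mathsf A_j\Phi=L_j\bar L_j\Phi-\bar R_j\Phi,\qquad
\mathsf B_j\Phi=\lambda^2\dbar(\lambda^{-1}\bar L_j\Phi),\qquad
\mathsf C\Phi=\lambda^2\Phi_{z\bar z}.
\end{gather*}
They are real by (ii), and they obey the chain rule
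\begin{equation}\label{eq:chain}
\mathcal H_j(\chi\circ\Phi)(\eta)=\chi'(\Phi)\,\mathcal H_j\Phi(\eta)+\chi''(\Phi)\,|\bar L_j\Phi+\eta V\Phi|^2.
\end{equation}

\section{A weighted estimate}\label{sec:est}

Let $\mathcal A$ be the class of smooth functions on $B\times\D$ that stay locally bounded on $B\times\overline\D$ after applying any number of smooth vector fields tangent to $B\times S^1$. We use real weights $\Phi\in-M\log\lambda+\mathcal A$, where $M\ge4$ is an integer, and we put $\Phi_1=\Phi-\log\lambda$. For $u\in C^\infty(S^1)$ and $b\in B$ let
\[
[u]_b=\sup\Big\{\Big|\frac1{2i}\oint up\,dz\Big|:\ p\text{ a polynomial},\ \int_\D|p|^2e^{-\Phi_1(b,z)}dA\le1\Big\}.
\]
This Hilbert seminorm vanishes exactly when $u$ extends holomorphically to $\D$. By Stokes' theorem, every $C^1$ extension $\tilde u$ satisfies
\begin{equation}\label{eq:ext}
[u]_b^2\le\int_\D|\dbar\tilde u|^2e^{\Phi_1}dA.
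\end{equation}
For $u$ on $B\times S^1$ put $\nn u^2=\int[u(b,\cdot)]_b^2\,db$, where $db$ is a fixed smooth density.

Given $\kappa_*\in(0,1]$ and $\tau\ge1$, put $\kappa=\kappa_*/(1+\sqrt\lambda\log\tau)$. Let $\kappa_0=1$ and $\kappa_j=\kappa$ for $j\ge1$. For $\eta\in\C^{n+1}$ set
\[
Q\Phi=\sum_{j=0}^n\kappa_j\mathcal H_j\Phi(\eta_j),\qquad\mathcal E=1+\sum_{j=0}^n\kappa_j|\eta_j|^2.
\]
Inequalities between these quantities are meant for all $\eta$.

\begin{pp}\label{pp:est}
Let $B_0\subset B$ be compact. There is $C_0$, independent of $M$, $\tau$ and $\Phi$, with the following property. If $Q\Phi\ge\Theta\kappa^{-1}\mathcal E$ over $B_0$ for a constant $\Theta\ge C_0$, then every smooth $u$ supported in $B_0\times S^1$ satisfies
\[
\Theta\nn u^2\le4\sum_j\nn{L_ju}^2.
\]
The constant $C_0$ is uniform for $\Gamma$ in bounded subsets of $C^\infty$.
\end{pp}
\begin{proof}
\textbf{Step (1): the minimal extension.} By the Riesz theorem there is $\beta(b,z)$, holomorphic in $z$ and supported over $B_0$, such that $\alpha=\bar\beta e^{-\Phi}$ satisfies $\int_\D\alpha p\,dA=\frac1{2i}\oint up\,dz$ for all polynomials $p$.

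The function $\beta$ is smooth on $B\times\overline\D$. Indeed, write $e^{-\Phi}=\lambda^Mw$ with $w^{\pm1}\in\mathcal A$. Then $\beta=T_w^{-1}\beta_0$, where $\beta_0$ is the representative for the weight $\lambda^M$ and $T_w$ is the Toeplitz operator on the corresponding Bergman space. Both $\beta_0$ and $T_w$ depend smoothly, in norm, on $b$ and on rotations of the disc. Hence so does $\beta$. Its Taylor coefficients therefore decay rapidly, with all their $b$-derivatives.

Thus $\alpha\in\lambda^M\mathcal A$. On $S^1$, the function $u$ differs from the Cauchy transform of $\alpha$ by a smooth function without negative Fourier modes. So $u$ has a $C^2$ extension $\tilde u$ with $\dbar\tilde u=\alpha$. By \eqref{eq:ext},
\begin{equation}\label{eq:s1}
\nn u^2\le\int|\beta|^2d\mu,\qquad d\mu=\lambda^{-1}e^{-\Phi}db\,dA.
\end{equation}

Fix $j$ and drop it from $L,R,\mathsf A,\mathsf B$. By Lemma \ref{lm:L}(i), $[\dbar,L]=c\,\dbar$ with $c$ smooth. Hence the extension $L\tilde u$ of $Lu$ satisfies
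\[
\dbar(L\tilde u)=(L+c)\alpha=\bar\zeta e^{-\Phi_1},\qquad\zeta=\lambda^{-1}(\bar L-\bar L\Phi+\bar c)\beta.
\]
By \eqref{eq:key},
\begin{equation}\label{eq:dzeta}
\lambda^2\dbar\zeta=L\beta-(\mathsf B\Phi)\beta+O(|\beta|).
\end{equation}

\textbf{Step (2): a lower bound for $\zeta$.} The derivatives of $\log\kappa_j$ and $\log\lambda$ along vector fields tangent to the boundary are bounded, uniformly in $\tau$. So in $L^2(\kappa_j\mu)$ we have $\lambda\zeta=-D^*\beta$, where $D=L+c'$ and $c',\bar Lc'$ are bounded. Also $R^*=-\bar R+\bar R\Phi+O(1)$. Lemma \ref{lm:L}(ii) now gives
\[
[D,D^*]=R+R^*+\mathsf A\Phi+O(1).
\]
Since $\bar V\beta=0$, the function $R\beta$ is a combination of the $L_k\beta$. The identity $\|D^*\beta\|^2=\|D\beta\|^2+\langle[D,D^*]\beta,\beta\rangle$ yields
\begin{equation}\label{eq:s2}
\int\kappa_j|\zeta|^2e^{-\Phi_1}\ge\int\kappa_j\Big(|L\beta|^2+\mathsf A\Phi|\beta|^2-C|\beta|^2-C|\beta|\sum_k|L_k\beta|\Big)d\mu.
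\end{equation}

\textbf{Step (3): an upper bound for $\zeta$.} Apply Step (1) to $Lu$ with the weight $\Phi_1$. It gives $\beta'$, holomorphic in $z$, with $\int|\beta'|^2e^{-\Phi_1}=\nn{Lu}^2$. It also gives a second extension of $Lu$. The difference $G$ of the two extensions vanishes on $S^1$, and
\[
\dbar G=\bar\xi e^{-\Phi_1}\in\lambda^M\mathcal A,\qquad\xi=\zeta-\beta'.
\]
Integrating this equation radially, together with its angular derivatives, gives $G=O(\lambda^{M+1})$ and $\nabla_zG=O(\lambda^M)$. So no boundary terms occur below. Direct differentiation gives
\[
\partial_z\dbar(|G|^2e^{\Phi_1})=|\xi|^2e^{-\Phi_1}+\big(|G_z+G\Phi_{1,z}|^2+\Phi_{1,z\bar z}|G|^2\big)e^{\Phi_1}+2\re(G\,\dbar\zeta).
\]
Integrate against $\kappa_j$ and use $|\mathsf C\kappa_j|\le C\kappa_j$. This gives
\[
\int\kappa_j|\xi|^2e^{-\Phi_1}\le\int\kappa_j\big(2|G||\dbar\zeta|-(\mathsf C\Phi-C)\lambda^{-2}|G|^2e^{\Phi_1}\big).
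\]
As $|V\kappa_j|\le\kappa_j$, the cross term in $|\zeta|^2=|\xi+\beta'|^2$ satisfies
\[
2\re\int\kappa_j\beta'\dbar G=-2\re\int\beta'G\,\dbar\kappa_j\le\nn{Lu}^2+\int\kappa_j\lambda^{-2}|G|^2e^{\Phi_1}.
\]
The hypothesis implies $\mathsf C\Phi\ge\Theta$. Adding the terms and maximizing over $|G|$, we obtain
\begin{equation}\label{eq:s3}
\int\kappa_j|\zeta|^2e^{-\Phi_1}\le2\nn{Lu}^2+\int\kappa_j\frac{|\lambda^2\dbar\zeta|^2}{\mathsf C\Phi-C}\,d\mu.
\end{equation}

\textbf{Step (4): summation.} Use \eqref{eq:dzeta} and the inequality $|p+q|^2/(r+4)\le|p|^2/r+|q|^2/4$. The fraction in \eqref{eq:s3} is then at most
\[
\frac{|\mathsf B\Phi|^2}{\mathsf C\Phi-C'}|\beta|^2+\frac12|L\beta|^2+C|\beta|^2.
\]
Combine \eqref{eq:s2} and \eqref{eq:s3}, sum over $j$, and absorb the products $|\beta||L_k\beta|$ into $\frac12\kappa_k|L_k\beta|^2+C\kappa^{-1}|\beta|^2$. The result is
\[
\int\Big(\sum_j\kappa_j\Big(\mathsf A_j\Phi-\frac{|\mathsf B_j\Phi|^2}{\mathsf C\Phi-C'}\Big)-\frac C\kappa\Big)|\beta|^2d\mu\le2\sum_j\nn{L_ju}^2.
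\]
The inner sum is the minimum over $\eta$ of $Q\Phi-C'\sum\kappa_j|\eta_j|^2$. It is at least $\Theta/\kappa$ when $\Theta\ge C'$. Now \eqref{eq:s1} finishes the proof.
\end{proof}

\section{Construction of the weight}\label{sec:weight}

Write $x=(x_1,x_2,x')$, and similarly for vectors. For a small $a>0$ put
\begin{gather*}
f=x_2+x_1^2-|x'|^2,\qquad\omega_0=f-\tfrac12|x|^2,\qquad\omega=\omega_0-2\mathsf p,\qquad\mathsf p=|e_1'|^2+|e_2'|^2,\\
\mathcal C=\{|v'|<a|(v_1,v_2)|\},\qquad\mathcal U=\{v\in\mathcal C:|v_2|<a|v_1|\}.
\end{gather*}
Thus $\omega$ is a function on $B$. We choose the following to be small, in this order: the number $a$, the radius of the ball $O$ centered at $0$, a number $s_0>0$, and the $C^3$ norm of $\Gamma$ on the unit ball. Constants are uniform for $s\in[-s_0,0)$ and for such $\Gamma$ in a bounded subset of $C^\infty$. Let $\mathcal P_0\subset\mathcal P$ be a compact neighborhood of the set of planes that meet $\overline{\mathcal U}\setminus0$. Let $B_0$ be the product of $\{|x|^2\le4s_0\}\subset O$ and $\mathcal P_0$. Finally, put
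\[
\Phi_0=-\log\lambda+|x|^2.
\]

\begin{pp}\label{pp:weight}
There are $\kappa_*>0$, a compact set $\mathcal K\subset\mathcal P_0^\circ\times S^1$ on which $v\in\C\cdot\mathcal C$, and functions $0\le\psi=\psi_s$, uniformly bounded in $\mathcal A$, with the following properties.
\begin{enumerate}
\item[(i)] $\psi(x,\Pi,re^{i\vartheta})=0$ for all $r$, unless $\omega_0(x)>s$ and $(\Pi,e^{i\vartheta})\in\mathcal K$.
\item[(ii)] $\psi\ge\exp(-C\delta^{-12})\lambda^2$ wherever $\omega\ge s+\delta$, for $\delta>0$.
\item[(iii)] For large $M$ and $\tau$, and $0\le\tau'\le\tau$, the weight
\begin{equation}\label{eq:Phi}
\Phi=M\big(\Phi_0-e^{-\Phi_0/2}\log\tau\big)+\tau'\psi
\end{equation}
satisfies $Q\Phi\ge cM\kappa^{-1}\mathcal E$ over $B_0$, with $c>0$ independent of $M,\tau,\tau'$.
\end{enumerate}
\end{pp}
\begin{proof}
\textbf{Step (1): the background weight.} Consider $\mathcal H_j\Phi_0(\eta)-\frac12|\bar L_j\Phi_0+\eta V\Phi_0|^2$. Its coefficients are continuous on the closed disc, and that of $|\eta|^2$ is $1-|z|^2/2$. So it is at least $\frac14|\eta|^2-C$. If $j=0$, $\Gamma=0$ and $x=0$, then $L_0=v\cdot\partial_x$ and the expression equals $2|v|^2+(1-|z|^2/2)|\eta|^2$, with $|v|^2\ge2$. By continuity and \eqref{eq:chain}, for $\kappa_*$ small,
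\begin{equation}\label{eq:base}
Q\Phi_0\ge c\,\mathcal E,\qquad Q(-e^{-\Phi_0/2})\ge c\sqrt\lambda\,\mathcal E.
\end{equation}
For (iii) it is therefore enough to arrange that $Q\psi\ge-\tau^{-1}\mathcal E$.

\textbf{Step (2): near the tangent direction.} For $x\in O$ and $v\in\mathcal U$, the function $\omega_0$ is strictly convex along the geodesic $\gamma=\gamma_{x,v}$. It has a minimum at a nearby time $t_*$. Put
\[
\rho(x,v)=\omega_0(\gamma(t_*))-|\dot\gamma'(t_*)|^2/|\dot\gamma(t_*)|^2.
\]
Then $\rho\le\omega_0(x)$, $X\rho=0$, and $\rho$ is even and homogeneous of degree zero. When $\Gamma=0$ and $x=0$, we have $\rho\le-v_2^2/(2v_1^2)-|v'|^2/|v|^2$. Hence, with our choices, $\rho<-s_0$ outside a fixed closed subcone of $\mathcal U$.

Regard $\rho$ as a function on part of $B\times S^1$, and extend it to $z\neq0$ as a constant on radii. By Lemma \ref{lm:L}(iii), $L_j\rho$ and $\bar L_j\rho$ vanish on $S^1$. So $|Q\rho|\le C\lambda\mathcal E$ for $|z|\ge\frac12$. By \eqref{eq:base}, for $C_1$ large the function
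\[
\theta_1=\rho-s-C_1e^{-\Phi_0/2}
\]
is negative for $|z|\le\frac12$ and satisfies $Q\theta_1\ge\sqrt\lambda\,\mathcal E$ for $|z|\ge\frac12$. Let $\chi(t)=\int_0^te^{-1/r}dr$ for $t>0$, and $\chi(t)=0$ otherwise. Then $\psi_1=\chi(\theta_1)$, extended by zero, belongs to $\mathcal A$. By \eqref{eq:chain},
\begin{equation}\label{eq:psi1}
Q\psi_1\ge\chi'(\theta_1)\sqrt\lambda\,\mathcal E\ge0.
\end{equation}

Put $\varpi=\omega-s$, and work from now on in $\{\varpi>0\}$. There $\varpi$ and $\mathsf p$ are small, so $\Pi$ is close to the $(x_1,x_2)$-plane. Let $\ell_j=L_j\omega$ and $\ell=\ell_0$. Since $|Z_0\omega|$ is close to $1$, we have $\ell=(z-z_0)\bar Z_0\omega$ with $|z_0|=1$. In particular $\lambda\le C|\ell|$.

A unit vector $v_0\in\Pi$ in the direction given by $z_0$ satisfies $|v_0'|^2\le\mathsf p$. Because $|d\mathsf p|\le C\sqrt{\mathsf p}$, it also satisfies $|d\omega_0(v_0)|\le C\|\Gamma\|_\infty\sqrt{\mathsf p}$. So $v_0\in\mathcal U$ and $|t_*|\le C\|\Gamma\|_\infty\sqrt{\mathsf p}$. As $\Gamma$ is small, $\rho(x,v_0)\ge\omega_0-2\mathsf p=\omega$. Consequently, for a small $c_1>0$,
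\begin{equation}\label{eq:overlap}
|\ell|\le2c_1\varpi^2\quad\Longrightarrow\quad\theta_1\ge\varpi-C|\ell|^{1/2}\ge\varpi/2.
\end{equation}

\textbf{Step (3): the rest of the disc.} On $\{|\ell|\ge c_1\varpi^2\}$ define
\[
\psi_2=e^{2\theta_2},\qquad\theta_2=\Lambda(\varpi)+\log\lambda-\log|\ell|^2,\qquad\Lambda(t)=-At^{-12},
\]
where $A$ is large. Write $\Lambda'$ for $\Lambda'(\varpi)$. We have $\mathsf B_j\omega=\ell_j$ by \eqref{eq:key}, and $\bar z\ell+\lambda\bar Z_0\omega=\bar\ell$. Therefore
\begin{gather*}
V\theta_2=-\bar\ell/\ell,\qquad\bar L_j\theta_2=\Lambda'\bar\ell_j+O(|\ell|^{-1}),\qquad\mathsf C\theta_2=-1,\\
\mathsf B_j\theta_2=\Lambda'\ell_j+O(|\ell|^{-2}),\qquad\mathsf A_j\theta_2=\Lambda''|\ell_j|^2+O(\Lambda'+|\ell|^{-2}),
\end{gather*}
with constants independent of $A$. Put $\Delta_j=\ell_j-\ell\bar\ell_j/\bar\ell$. Then $\Delta_0=0$. Also $|\Delta_j|\le C\lambda/|\ell|$, because $\ell_j\bar\ell-\ell\bar\ell_j=2i\lambda\operatorname{Im}(Z_j\omega\,\bar Z_0\omega)$. With $\tilde\eta=\eta-\Lambda'\ell_j$, the chain rule gives
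\[
\frac{\mathcal H_j\psi_2(\eta)}{2\psi_2}=(\Lambda'^2+\Lambda'')|\ell_j|^2+2|\tilde\eta+\Lambda'\Delta_j|^2-|\tilde\eta|^2+O\big(|\ell|^{-2}(\Lambda'+|\tilde\eta|)\big).
\]
The two middle terms add up to at least $\frac12|\tilde\eta|^2-6\Lambda'^2|\Delta_j|^2$, and $|\Lambda''|\le\Lambda'^2/2$. Hence
\[
Q\psi_2\ge\psi_2\Lambda'^2|\ell|^2\Big(1-\frac C{\Lambda'|\ell|^6}-\frac{C\kappa\lambda^2}{|\ell|^4}\Big).
\]
Here $\Lambda'|\ell|^6\ge12Ac_1^6$. Moreover $\kappa\lambda^2|\ell|^{-4}\le\lambda^{3/2}|\ell|^{-4}/\log\tau\le C\varpi^{-5}/\log\tau$. Fix $A$ large. Then $Q\psi_2\ge0$ unless $\varpi^5\le C/\log\tau$. In that case $Q\psi_2\ge-C\exp(-\varpi^{-12})\ge-\tau^{-1}$ for large $\tau$.

\textbf{Step (4): gluing.} Take a smooth $\chi_0\ge0$ that vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Put
\[
\psi=\psi_1+c_2\,\chi_0\big(|\ell|/(c_1\varpi^2)\big)\psi_2.
\]
The second term, extended by zero, is smooth on $B\times\overline\D$, because $e^{2\Lambda(\varpi)}$ dominates all powers of $1/\varpi$. Where $c_1\varpi^2\le|\ell|\le2c_1\varpi^2$, we have
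\[
|Q(\chi_0\psi_2)|\le C\varpi^{-C}e^{2\Lambda}\lambda^2\mathcal E\le Ce^{-2/\varpi}\sqrt\lambda\,\mathcal E\le C\,Q\psi_1
\]
by \eqref{eq:psi1} and \eqref{eq:overlap}. So $Q\psi\ge-\tau^{-1}\mathcal E$ everywhere when $c_2$ is small, which proves (iii). Property (i) follows from $\rho\le\omega_0$, $\omega\le\omega_0$, and the location of $\{\rho>-s_0\}$ and $\{\omega>-s_0\}$. For (ii), use $\psi_1$ and \eqref{eq:overlap} where $|\ell|\le2c_1\varpi^2$, and use $\psi_2$ elsewhere.
\end{proof}

Let $m=\dim B$. Fix vector fields $D_1,D_2,\dots$, finite in number, that span $TB$. On $S^1$ let $D_0=(iz)^{-1}\partial_{\arg z}$, so that $D_0z=1$. We write $D^I$ for ordered products of these fields.

\begin{lm}\label{lm:norm}
For the weight \eqref{eq:Phi}, the following hold, with constants $C$ that may depend on $M$.
\begin{enumerate}
\item[(i)] $[pu]_b\le[u]_b\sup_\D|p|$ for polynomials $p$.
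\item[(ii)] $[u]_b\le Ce^{C\tau'}\|u\|_{C^{M+1}}$. The exponential can be omitted if $\psi(b,\cdot)$ vanishes on all radii ending in $\supp u$.
\item[(iii)] Each $u$ has an extension with $\sup|\tilde u|+\|e^{\Phi_1/2}\dbar\tilde u\|_{L^2(\D)}\le\tau^C([u]_b+\sup|u|)$.
\item[(iv)] If $u$ is supported over $B_0$, then $\sup_b[u]_b\le C\tau^m\sum_{|I|\le m}\nn{D^Iu}$.
\item[(v)] If $\tau'=\tau\ge\exp(C\delta^{-12})$ and $\omega(b)\ge s+\delta$, then all negative Fourier coefficients of $u$ are bounded by $C\tau^{-M/16}[u]_b$.
\end{enumerate}
\end{lm}
\begin{proof}
Part (i) is clear. For (ii), apply \eqref{eq:ext} to $\sum_{k\le M}(\log|z|)^k(-i\partial_{\arg z})^ku/k!$, multiplied by a radial cutoff. Its $\dbar$-derivative is $O(\lambda^M)$.

For (iii), take the minimal extension for the weight $\Phi_1$. It has $\dbar\tilde u=\bar\beta e^{-\Phi_1}$ and gives equality in \eqref{eq:ext}. On discs of radius $c\lambda/\tau$ the oscillation of $\Phi_1$ is bounded. So the mean value inequality gives $|\beta|^2e^{-\Phi_1}\le C\tau^2\lambda^{-2}[u]_b^2$. Since $e^{-\Phi}\le(\lambda\tau)^M$, we get $|\dbar\tilde u|\le\tau^C[u]_b$. The Cauchy transform and the maximum principle now bound $\tilde u$.

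On balls of radius $1/\tau$ in $B$, the seminorms $[\,\cdot\,]_b$ are uniformly equivalent. Thus (iv) is the rescaled Sobolev inequality for functions with values in a Hilbert space.

For (v), test against $p=z^k$. By Proposition \ref{pp:weight}(ii),
\[
\int_\D e^{-\Phi_1}dA\le\int_\D\lambda^M\exp\big(M\sqrt\lambda\log\tau-\tau^{1/2}\lambda^2\big)dA\le C\tau^{-M/8}.
\]
The last bound follows by splitting the integral at $\lambda=\tau^{-1/8}$.
\end{proof}

\section{Local rigidity}\label{sec:local}

In this section we prove Theorem \ref{thm:local}. We first reduce to the model of Section \ref{sec:weight}, then treat the linear case, and then the nonlinear one.

\subsection{Setup}
The hypotheses of (i) are symmetric, so we assume that $\hat g$ is Gevrey and use a Gevrey chart for it. In case (ii) we put $\hat g=g$ and use any chart. After a quadratic change of coordinates, we may assume that $x_0=0$, $\dot\gamma_0(0)=\partial_1$, $df(0)=dx_2$, and $\Gamma(0)=\hat\Gamma(0)=0$. Then $\partial_1^2f(0)>0$, so near $0$ the set $\{f>0\}$ contains $\{x_2+cx_1^2-C|x'|^2>0\}$. After scaling $x_2$ and $x'$, we may replace $f$ by the function $f$ of Section \ref{sec:weight}. The conclusion for the original $f$ will follow, since isometries and Killing fields are determined by their germs. We shorten $\gamma_0$ so that $f$ is strictly convex along all nearby geodesics.

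Now pull back by the dilation $x\mapsto(rx_1,r^2x_2,rx')$. It preserves $\{f>0\}$ and multiplies each Christoffel symbol by a nonnegative power of $r$. So as $r\to0$, both connections tend to zero in $C^\infty$ on the unit ball, and $\hat\Gamma$ keeps uniform Gevrey bounds. For $a$ and $r$ small, the geodesics through $O$ with directions in $\mathcal U$ come from geodesics near $\gamma_0$.

Let $t_0=a/10$, let $x\in O$, and let $v\in\mathcal C$ be a unit vector. Consider $\gamma_{x,v}$ on $[-t_0,t_0]$. If $|v_2|\ge a/2$, then $f$ and $\omega_0$ are strictly monotone along it. Otherwise $v\in\mathcal U$, and both are strictly convex along it. As $O$ is small, we conclude:
\begin{enumerate}
\item[(G1)] In one of the two time directions, $\omega_0\circ\gamma_{x,v}$ is nondecreasing, and $f\ge\omega_0>0$ at the endpoint.
\item[(G2)] The set $I_{x,v}=\{|t|\le t_0:f(\gamma_{x,v}(t))>0\}$ has at most two components. If it has two, they are linked by the hypothesis of the theorem.
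\end{enumerate}
Note also that
\begin{equation}\label{eq:lens}
\{f\le0,\ \omega_0\ge s\}\subset\{|x|^2\le2|s|\}\qquad(s<0).
\end{equation}

We shall use a cutoff $\chi=\chi_1(x)\chi_2(\Pi,z)$ on $B\times S^1$. Here $\chi_1=1$ on $\{\omega_0\ge s\}$, $\supp\chi_1\subset\{\omega_0>s-\delta\}$, and $\partial^\alpha\chi_1=O(\delta^{-|\alpha|})$. The function $\chi_2$ equals $1$ near $\mathcal K$, and is supported where $\Pi\in\mathcal P_0$ and $v\in\C\cdot\mathcal C$.

\subsection{The linear case}
\begin{proof}[Proof of Theorem \ref{thm:local}(ii)]
For $t\in I_{x,v}$ put $u(x,v)=-\frac12\int_0^th(\dot\gamma_{x,v},\dot\gamma_{x,v})$. By (G2), this does not depend on $t$. It defines a smooth odd function on $O\times\mathcal C$, homogeneous of degree one. It vanishes over $\{f\ge0\}$, and $Xu=\frac12h(v,v)$.

Take $s=-s_0$, $\delta=s_0$ and $U=\chi u$. By \eqref{eq:lens}, $U$ is supported over $B_0$. When $\omega_0(x)>s$, the function $L_jU-a_jU$ agrees near $\mathcal K$ with a polynomial in $z$. Proposition \ref{pp:weight}(i) and Lemma \ref{lm:norm}(ii) show that $\nn{L_jU-a_jU}$ is bounded uniformly in $\tau'=\tau$. For large $M$, Proposition \ref{pp:est} and Lemma \ref{lm:norm}(i) then bound $\nn U$ uniformly.

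Let $\tau\to\infty$. By Lemma \ref{lm:norm}(v), $u(b,\cdot)$ has no negative Fourier modes when $\omega(b)>s$. So the real odd function $u(x,e_1\cos\vartheta+e_2\sin\vartheta)$ has no modes below $-1$. This means that $u(x,\cdot)$ is linear on $\Pi$. Hence $\partial_v^2u(x,v)(w,w)=0$ for $(x,v,w)$ near $(0,\partial_1,\partial_2)$. It follows that $u=g(Y(x),v)$ near $(0,\partial_1)$, for some vector field $Y$. The equation for $Xu$ now reads $\mathcal L_Yg=h$.
\end{proof}

\subsection{The nonlinear case}
For $t\in I_{x,v}$, follow the geodesic flow of $g$ from $(x,v)$ for time $t$, and then that of $\hat g$ for time $-t$. Call the result $(y,w)$. By (G2) it does not depend on $t$. The functions $y$ and $w$ extend to $O\times\mathcal C$ with degrees $0$ and $1$, as in Lemma \ref{lm:L}(iii). They are smooth, they equal $(x,v)$ over $\{f\ge0\}$, and they converge to $(x,v)$ in $C^\infty$ as $r\to0$. They satisfy $Xy=w$ and $Xw=-\hat\Gamma(y)(w,w)$. Put
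\begin{gather*}
\phi(x)=y(x,\partial_1),\qquad w_0=d\phi\,v,\qquad u=(u^1,u^2)=(y-\phi,\ w-w_0),\\
H(v,v)=\partial^2\phi(v,v)-d\phi\,\Gamma(v,v)+\hat\Gamma(\phi)(w_0,w_0).
\end{gather*}
The tensor $H$ vanishes exactly where $\phi$ is affine. We have
\begin{equation}\label{eq:u}
\begin{aligned}
Xu^1&=u^2,\\
Xu^2&=-\hat\Gamma(\phi+u^1)(w_0+u^2,w_0+u^2)+\hat\Gamma(\phi)(w_0,w_0)-H(v,v).
\end{aligned}
\end{equation}
Let $\epsilon(s)=\sup\{|H(x)|:x\in O,\ \omega_0(x)>s\}$.

\begin{lm}\label{lm:step}
There are $\sigma,C>0$, independent of $r$, with the following property. Suppose that $[s-3\delta,s+3\delta]\subset[-s_0,0)$, that $0<\epsilon\le\exp(-C\delta^{-12})$, and that $\epsilon(s-3\delta)\le\epsilon$. Then $\epsilon(s+3\delta)\le\epsilon^{1+\sigma/2}$.
\end{lm}
\begin{proof}
We fix first $M$, then $\sigma$, and then an interpolation loss $\nu\ll\sigma$. We take $\tau=\epsilon^{-\sigma}$. Powers of $1/\delta$ are absorbed by $\epsilon^{-\nu}$. The constant $C$ is chosen last, so $\epsilon$ is as small as needed.

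\textbf{Step (1): localization.} Let $\omega_0(x)>s-3\delta$. Follow $\gamma_{x,v}$ in the direction given by (G1) until it reaches $\{f\ge0\}$. By \eqref{eq:lens} it stays in $O$. Its image under $\phi$ solves the geodesic equation of $\hat g$ up to $O(\epsilon)$. Gronwall's inequality gives $|u|\le C\epsilon$ for unit $v$. By interpolation, $U=\chi u$ is $O(\epsilon^{1-\nu})$ in every $C^k(B\times S^1)$.

By \eqref{eq:u} and Lemma \ref{lm:L}(iii),
\[
L_ju=F_j(b,z,u)-\delta_{j0}(0,H(v,v)),\qquad F_j(b,z,0)=0.
\]
Here $F_j$ is polynomial in $z$ and $u^2$, and depends on $u^1$ through $\hat\Gamma(\phi+u^1)$. The function $L_jU-F_j(U)$ is $O(\epsilon^{1-\nu})$ in every $C^k$. When $\omega_0(x)>s$, it agrees near $\mathcal K$ with a polynomial in $z$. By Lemma \ref{lm:norm}(ii), each of its derivatives $D^I$ has seminorm $O(\epsilon^{1-\nu})$, uniformly in $\tau'$.

Define $F_j^\tau$ by replacing $\hat\Gamma$ with the entire function $\hat\Gamma_\tau$ of \eqref{eq:gev}. Since $U^1$ is real, the resulting error has seminorm $O(e^{C\tau-c\tau^2})=O(\epsilon)$. This is the only place where Gevrey regularity is used. We have shown that
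\begin{equation}\label{eq:source}
\nn{D^I(L_jU-F_j^\tau(U))}\le C_I\epsilon^{1-\nu},\qquad0\le\tau'\le\tau.
\end{equation}

\textbf{Step (2): increasing $\tau'$.} Let $\mathbf U=(D^IU)_{|I|\le2m}$. By Lemma \ref{lm:L}(i), $[L_j,D_i]$ is a combination of the $D_k$ with coefficients polynomial in $z$. Now apply Taylor's formula and the chain rule. Each component of $L_j\mathbf U$ is a sum of terms of three kinds:
\begin{itemize}
\item the terms estimated in \eqref{eq:source};
\item terms linear in $\mathbf U$, whose coefficients are polynomial in $z$ and bounded independently of $M$ and $\tau$;
\item products $q(b,z,U)\,D^{I_1}U\cdots D^{I_l}U$ with $l\ge2$ and $\sum|I_i|\le2m$.
\end{itemize}
By \eqref{eq:gev}, $q$ is holomorphic in $(z,U)$. It and its first derivatives are uniformly bounded for $|U|\le\tau^{-2\mathsf s}$.

Suppose that $\nn{\mathbf U}\le\epsilon^{1/2}$ for some $\tau'$. Extend each $D^IU(b,\cdot)$ by Lemma \ref{lm:norm}(iii). For $|I|\le m$, part (iv) shows that the norm in (iii) is at most $\tau^{C_2}\epsilon^{1/2}$. The exponent $C_2$ depends only on $M$ and $n$. For $\sigma$ small, this bound is less than $\tau^{-2\mathsf s}$. So we may insert the extensions into each product and use \eqref{eq:ext}. At most one factor has $|I_i|>m$. By the Leibniz rule, the seminorm of the product at $b$ is therefore at most
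\[
C\tau^{2C_2}\epsilon^{1/2}\big([\mathbf U]_b+\epsilon^{1-\nu}\big)\le C\epsilon^{1/4}\big([\mathbf U]_b+\epsilon^{1-\nu}\big),
\]
again for $\sigma$ small. Propositions \ref{pp:est} and \ref{pp:weight} give
\[
c\sqrt M\,\nn{\mathbf U}\le(C_3+C\epsilon^{1/4})\nn{\mathbf U}+C\epsilon^{1-\nu},
\]
with $C_3$ independent of $M$. Fix $M\ge16(m+1)$ large. We have proved that $\nn{\mathbf U}\le\epsilon^{1/2}$ implies $\nn{\mathbf U}\le C\epsilon^{1-\nu}$.

The latter bound holds for $\tau'=0$ by Lemma \ref{lm:norm}(ii). Increasing $\tau'$ by at most $1$ changes the seminorm by a bounded factor. By induction the bound holds for $\tau'=\tau$.

\textbf{Step (3): the gain.} Let $\omega(b)\ge s+\delta$. Then $U=u$ on the whole circle. By Lemma \ref{lm:norm}(iv) and (v), the negative Fourier coefficients of $u^1(b,\cdot)$ are $O(\tau^{-1}\epsilon^{1-\nu})$. Since $u^1$ is real, so are the positive ones. As $u^1$ is bounded in $C^\infty$, its oscillation on the circle is $O(\epsilon^{1+\sigma-2\nu})$.

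Apply this to the plane spanned by $\partial_1$ and $v$, where $|v-\partial_2|\le c\delta$ and $\omega_0(x)\ge s+2\delta$. Since $u^1(x,\partial_1)=0$, we get $|u^1(x,v)|\le C\epsilon^{1+\sigma-2\nu}$. Interpolation and \eqref{eq:u} then give $|H(v,v)|\le C\epsilon^{1+\sigma-3\nu}$ for $\omega_0(x)>s+3\delta$ and $|v-\partial_2|\le c\delta/2$. As $H$ is quadratic in $v$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(i)]
Let $\delta_k=s_0/(24k^2)$, so that $\sum_{k\ge1}6\delta_k<s_0/2$. Put $\epsilon_{k+1}=\epsilon_k^{1+\sigma/2}$. If $\epsilon_1$ is small, then $\epsilon_k\le\exp(-C\delta_k^{-12})$ for all $k$. Choose $r$ so small that $\epsilon(-s_0)\le\epsilon_1$. Repeated use of Lemma \ref{lm:step} gives $\epsilon(-s_0/2)=0$. Thus $\phi$ is affine near $0$. The tensor $\phi^*\hat g-g$ is then parallel, and it vanishes on $\{f>0\}$. So it is zero.
\end{proof}

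\section{Continuation along geodesics}\label{sec:cont}

We treat two cases together. In the \emph{nonlinear case}, $(N,g)=(N_1,g_1)$, one of $g_1,g_2$ is Gevrey, and a \emph{solution} is a local isometry from an open subset of $N$ into $N_2$. In the \emph{linear case}, a solution is a local vector field with $\mathcal L_Yg=h$. A solution on a connected set is determined by any of its germs.

Let $\gamma:[0,1]\to N$ be a causal geodesic segment. Let solutions $\phi_0$ and $\phi_1$ be given near $\gamma(0)$ and $\gamma(1)$. In the nonlinear case we call $\gamma$ \emph{matched} if some $g_2$-geodesic on $[0,1]$ has end velocities $d\phi_0\dot\gamma(0)$ and $d\phi_1\dot\gamma(1)$. In the linear case we require \eqref{eq:lindata} instead, with $\phi_0$ and $\phi_1$ at the two ends. We call $\gamma$ \emph{rigid} if some solution near $\gamma$ agrees with $\phi_0$ and $\phi_1$ near the ends. Rigid segments are matched, and rigidity is an open condition.

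\begin{pp}\label{pp:pencil}
Let $\Omega\subset T_pN$ be a connected open set of timelike vectors. For each $w\in\Omega$, suppose that $\gamma_w|_{[0,1]}$ ends in the domain of $\phi_1$ and has no point conjugate to $p$. Suppose also that all segments near it are matched. If one of these segments is rigid, then all are.
\end{pp}
\begin{proof}
Rigidity is unaffected by small changes of length, so locally it depends only on the direction of $w$. Suppose the claim fails. Then some open coordinate ball of rigid directions has a non-rigid direction on its boundary. Choose coordinates $y=(y_1,\dots,y_{n-1})$ centered at this direction, such that all nearby non-rigid directions satisfy $y_1\le-|y|^2$. In polar coordinates about $p$,
\[
g=-dt^2+k_{ab}(t,y)\,dy_a\,dy_b,\qquad0<t\le T,
\]
with $k$ positive definite.

\textbf{Step (1): the radial candidate.} In the nonlinear case put $F(\exp_pw)=\exp_{\phi_0(p)}(d\phi_0w)$, $\hat g=F^*g_2$ and $K=\supp(g-\hat g)$. Wherever $\hat g$ is nondegenerate, the $t$-lines are affinely parametrized geodesics for it. In particular this holds near the closure of the complement of $K$.

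In the linear case, for $v$ near $\partial_t$, solve $Xu=\frac12h(v,v)$ with $u=g(\phi_0,v)$ for small $t$. Define $F$ by $g(F,\cdot)=\partial_vu|_{v=\partial_t}$, and put $h'=h-\mathcal L_Fg$ and $K=\supp h'$. The function $u-g(F,v)$ vanishes to second order on the $X$-invariant submanifold $\{v=\partial_t\}$. Applying $X$ gives $h'(\partial_t,\cdot)=0$.

In both cases $F=\phi_0$ for small $t$. By matching, $F=\phi_1$ for $t$ near $T$. So $K\subset\{t_1\le t\le t_2\}$ with $0<t_1<t_2<T$. Any solution along a radial segment that starts as $\phi_0$ equals $F$. Hence a radial segment is rigid exactly when it misses $K$. It follows that $K\subset\{y_1\le-|y|^2\}$ and that $K$ meets $\{y=0\}$.

\textbf{Step (2): a geodesic touching $K$ once.} Put
\[
\mathsf q(t)=\int_{t_1/2}^tk^{11}(t',0)\,dt',\qquad f=y_1+\tfrac12\epsilon\,\mathsf q(t)^2,
\]
for a small $\epsilon>0$. The maximum of $f$ on $K$ is positive. It is therefore attained at a point $x_*=(t_*,y_*)$ with $|y_*|^2\le C\epsilon$. Let $\gamma_0$ be the geodesic through $x_*$ with $\dot t=1$ and momentum $k_{ab}\dot y_b=-c\,\delta_{a1}$ there. Choose $c$ so that $\dot f=0$ at $x_*$. Then $c=\epsilon\mathsf q(t_*)+o(\epsilon)$.

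By Hamilton's equations, the derivatives of $\dot t$ and of the momentum are $O(\epsilon^2)$. So for $t_1/2\le t\le T$ the geodesic stays in $\{|y|\le C\sqrt\epsilon\}$, and
\[
\dot f=\epsilon\,k^{11}(t,0)\big(\mathsf q(t)-\mathsf q(t_*)\big)+o(\epsilon)\quad\text{in }C^1.
\]
Hence $f\circ\gamma_0$ has a nondegenerate minimum at $x_*$ and no other critical point. In particular, $\gamma_0$ meets $K$ only at $x_*$.

\textbf{Step (3): removing $x_*$.} Geodesics near $\gamma_0$ are matched. Along them $F$ is a solution, except in a small neighborhood of $x_*$. So Theorem \ref{thm:local} applies to a short piece of $\gamma_0$ and to $f-f(x_*)$, with $\hat g$ or $h'$ respectively. Note that $\partial_tf>0$ at $x_*$, so all nearby $t$-lines enter $\{f>f(x_*)\}$.

In the nonlinear case we get an isometry from $g$ to $\hat g$ that is the identity on $\{f>f(x_*)\}$. The $t$-lines are geodesics of both metrics, so this isometry is the identity near $x_*$. In the linear case we get $h'=\mathcal L_Yg$ with $Y=0$ on $\{f>f(x_*)\}$. The condition $h'(\partial_t,\cdot)=0$ says that $\partial_tY^t=0$ and $k_{ab}\partial_tY^b=\partial_aY^t$. So $Y=0$ near $x_*$. In either case $x_*\notin K$, which is a contradiction.
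\end{proof}

\begin{pp}\label{pp:null}
Let $\gamma:[0,1]\to N$ be a lightlike segment with no point conjugate to $\gamma(0)$. Suppose that all timelike segments near $\gamma$ are matched, and that those starting at $\gamma(0)$ are rigid. Then $\gamma$ is rigid.
\end{pp}
\begin{proof}
We may assume that $\gamma$ is future directed. Move $\gamma(0)$ slightly along a past timelike curve, to a point $p$. Let $\Omega$ consist of the timelike vectors at $p$ in a small fixed coordinate ball about $\dot\gamma(0)$. This set is convex. If $p$ is close to $\gamma(0)$, it contains a rigid vector, by openness. By Proposition \ref{pp:pencil}, all its vectors are rigid.

Fix $t_1>0$ so small that $\gamma([0,t_1])$ lies in the domain of $\phi_0$. There are no conjugate points, so for $t_1\le t\le1$ we can write $\gamma(t)=\exp_p(tw_t)$, with $w_t$ continuous and close to $\dot\gamma(0)$. By the first variation formula, the gradient of $g(tw_t,tw_t)$ with respect to $p$ is $-2tw_t$. Hence $w_t$ is timelike, and $w_t\in\Omega$. The solutions along the segments $\gamma_{w_t}$ agree for nearby values of $t$. Their germs at $\gamma(t)$ thus continue $\phi_0$ along $\gamma$ to $\phi_1$.
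\end{proof}

\section{Scattering and time separation rigidity}\label{sec:global}

\subsection{Sweeping by past light cones}
\begin{pp}\label{pp:sweep}
In either case of Section \ref{sec:cont}, let $\phi_0$ be a solution on an observation set $E$. Suppose that the segments from $\Sigma$ to $E^+$ are matched near the light cone. Then $\phi_0$ extends to a solution on $W\cup E$.
\end{pp}
\begin{proof}
Let $U$ be the set of $x\in J^+(\Sigma)$ for which some solution near $P(x)$ agrees with $\phi_0$ near $P(x)\cap\Sigma$. It is relatively open and contains $\Sigma$, and $P(x)\subset U$ for $x\in U$. The germ at a point of $U$ is determined by continuation along any causal curve from $\Sigma$. So these solutions define a single solution $\phi$ on $U$.

We have $\phi=\phi_0$ on $U\cap E$. Indeed, near any point of $U\cap E^+$ there is an open set of timelike segments from $\Sigma$ that are matched both by $\phi$ and by $\phi_0$. This determines the solution at their endpoints.

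It suffices to prove that $E^+\subset U$. The set $E\cap(U\cup J^-(\Sigma))$ is open and nonempty, and $E$ is connected. So we only need to show that a point $q\in E^+\cap\overline U$ belongs to $U$. Such a point satisfies
\begin{equation}\label{eq:cone}
I^-(q)\cap J^+(\Sigma)\subset U.
\end{equation}
Suppose that $q\notin U$. Let $x$ minimize a time function on the compact set $P(q)\setminus U$. Then $P(x)\setminus\{x\}\subset U$. We shall find a solution near $x$ that agrees with $\phi$ on $U$. This gives $x\in U$, a contradiction.

If $x=q$, take $\phi_0$. If $x\neq q$, it is enough to prove the following.
\begin{enumerate}
\item[$(*)$] There is a solution $F$ near a past directed timelike or geodesic lightlike arc from $x$ to some $x'\in P(x)\setminus\{x\}$, such that $F=\phi$ near $x'$.
\end{enumerate}
Indeed, each point of $U$ near $x$ is the start of a nearby past directed causal arc. This arc stays in $U$, so $F=\phi$ along it.

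By \eqref{eq:cone}, $x\in J^-(q)\setminus I^-(q)$. Hence $x$ lies on a past directed lightlike geodesic from $q$, which is maximizing up to $x$. Choose $q'\in E^+$ on it, just after $q$. No point between $q'$ and $x$, including $x$, is conjugate to $q'$; otherwise $x\ll q$. This remains true up to a point $x'$ slightly beyond $x$. Let $\gamma$ be the segment from $q'$ to $x'$, with the solutions $\phi_0$ and $\phi$ at its ends.

A timelike segment near $\gamma$ continues from near $x'$ to $\Sigma$ inside $U$. The prolonged segment is matched by hypothesis, and the added piece is matched by $\phi$. So the segment itself is matched. A timelike segment near $\gamma$ that starts at $q'$ lies, apart from $q'$, in the set \eqref{eq:cone}. It is rigid, because $\phi=\phi_0$ on $U\cap E$. By Proposition \ref{pp:null}, $\gamma$ is rigid. This proves $(*)$.
\end{proof}

The linear case of this proposition is Theorem \ref{thm:lin}.

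\subsection{Scattering rigidity}
\begin{proof}[Proof of Theorem \ref{thm:main}]
\textbf{Step (1): travel times.} As in \cite[Section 6]{YZ}, we use the first variation. For future timelike $w\in TE_1^+$, let $l_1(w)$ and $l_2(w)$ be the lengths of the geodesics from $\Sigma_1$ to $w$ and from $\Sigma_2$ to $d\varphi_0w$. The differential of $l_j$ is determined by the unit velocities at the two ends and the variations of the endpoints. By \eqref{eq:data}, $l_1-l_2$ is therefore constant on the timelike part of a small ball about each lightlike vector. Both lengths tend to zero at the light cone, so $l_1=l_2$. Thus $\varphi_0$ matches the segments from $\Sigma_1$ to $E_1^+$ near the light cone.

\textbf{Step (2): a local isometry.} In case (a), Proposition \ref{pp:sweep} extends $\varphi_0$ to a local isometry $\phi:W_1\cup E_1\to N_2$.

In case (b), let $Y_1$ be a future timelike Killing field of $g_1$. The quantity $g_1(Y_1,\dot\gamma)$ is constant along geodesics. So Theorem \ref{thm:lin} applies on $N_2$, with $h=0$ and $Y_0=(\varphi_0)_*Y_1$. It extends $Y_0$ to a Killing field $Y_2$ on $W_2\cup E_2$.

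Now repeat the proof of Proposition \ref{pp:sweep}. Gevrey regularity was used there only for $(*)$. On the set \eqref{eq:cone} we have $d\phi\,Y_1=Y_2\circ\phi$, by continuation from $\Sigma_1$. Moreover, $\phi$ maps this set into the compact set $P(\varphi_0(q))\subset W_2\cup E_2$, since it maps timelike curves from $\Sigma_1$ to $q$ to timelike curves from $\Sigma_2$ to $\varphi_0(q)$. Let $\Psi^j_t$ be the local flow of $Y_j$. By compactness, for small $t>0$ the map
\[
F=\Psi^2_t\circ\phi\circ\Psi^1_{-t}
\]
is defined near the orbit of $Y_1$ from $x$ to $x'=\Psi^1_{-t}(x)$. It is a local isometry and equals $\phi$ near $x'$. This proves $(*)$, so $\phi$ exists in case (b) as well.

\textbf{Step (3): bijectivity.} The map $\phi$ sends timelike curves from $\Sigma_1$ to $E_1^+$ to timelike curves from $\Sigma_2$ to $E_2^+$. So $\phi(W_1)\subset W_2$. Every point of $W_2$ lies on a past directed timelike geodesic from some $\varphi_0(q)\in E_2^+$ to $\Sigma_2$. This geodesic is the image of the corresponding one from $q$ to $\Sigma_1$. Hence $\phi(W_1)=W_2$.

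Suppose that $\phi(x)=\phi(\tilde x)$. Choose past timelike vectors at $x$ and $\tilde x$ with the same image. Their geodesics stay in $W_1$ until they reach $\Sigma_1$. Both are mapped to one geodesic, which meets $\Sigma_2$ only once. Since $\varphi_0$ is injective, they reach $\Sigma_1$ at the same parameter and with the same velocity. So $x=\tilde x$.
\end{proof}

\subsection{Time separation rigidity}
\begin{proof}[Proof of Theorem \ref{thm:sep}]
Let $c$ be a smooth curve. The limit of $d(c(0),c(t))/t$ as $t\to0^+$ equals $|g(\dot c(0),\dot c(0))|^{1/2}$ if $\dot c(0)$ is future timelike, and is zero otherwise. So $\varphi_0$ is an identification; compare \cite[Lemma 3.1]{YZ}. It remains to verify \eqref{eq:data}.

A causal segment without cut point is the unique maximizer between its ends, and its ends are not conjugate. Nearby causal segments are then maximizing too. Otherwise the maximizers with the same ends would subconverge to the given segment, contradicting the local injectivity of the exponential map. So having no cut point is an open condition.

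Consider a timelike segment without cut point, with ends $p,q\in E_1$. Then $d_1$ is smooth and positive near $(p,q)$. Hence $d_2$ is smooth and positive near $(\varphi_0(p),\varphi_0(q))$. Join these two points by a maximizing $g_2$-geodesic. By the first variation formula, its unit end velocities are given by the gradients of $d_2$. The same holds for the original segment and $d_1$. The two lengths agree, so the segment is matched.

Now let $\gamma$ be a lightlike geodesic from $\Sigma_1$ to $E_1^+$. The parameters at which it lies outside $E_1$ form a compact set. By hypothesis and openness, each component of this set lies in the interior of an interval that has no cut point and whose ends are mapped to $E_1$. Hence $\gamma$ can be cut, at points of $E_1$, into finitely many pieces, each of which lies in $E_1$ or has no cut point. The same subdivision works for nearby timelike geodesics, and all their pieces are matched. This proves \eqref{eq:data}, and Theorem \ref{thm:main} applies.
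\end{proof}

\end{document}
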